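\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\en}{\mathcal E}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Self-similar Schr\"odinger maps]{Forward self-similar Schr\"odinger maps in $\R^n$ with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct forward self-similar Schr\"odinger maps from initial data $u_0(x)=\sigma(x/|x|)$, where $\sigma$ is an arbitrary finite-energy map on the unit sphere. Neither smallness nor equivariance is assumed. If the target is the hyperbolic plane, or any Hermitian symmetric space of noncompact type, the solution exists in every dimension $n\geq2$ and is smooth for positive time. In the energy-critical dimension $n=2$ the datum has infinite energy near the origin, and the proof rests on a monotonicity formula that contains a quartic curvature correction. For an arbitrary compact K\"ahler target and $n\geq3$ we obtain a weak solution whose profile is smooth outside a closed set of locally finite $(n-2)$-dimensional measure. The latter result also holds for the Landau--Lifshitz--Gilbert equation with any damping.
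\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N$ be a complete K\"ahler manifold with complex structure $J$, and let $n\geq2$. This paper concerns the Schr\"odinger map equation
\begin{equation}\label{SM}
\partial_tu=J\tau(u),\qquad u:\R^n\times(0,\infty)\to N,
\end{equation}
where $\tau(u)=\sum_i\nabla_i\partial_iu$ is the tension field. For $N=\Sp^2$ it is the Heisenberg model $\partial_tu=u\times\Delta u$, and the hyperbolic plane $\mathbb H^2$ gives the defocusing counterpart. Equation \eqref{SM} is the case $(\alpha,\beta)=(0,1)$ of the Landau--Lifshitz--Gilbert equation
\begin{equation}\label{LLG}
\partial_tu=(\alpha+\beta J)\tau(u),\qquad \alpha\geq0,\quad\alpha^2+\beta^2=1 .
\end{equation}

The dilations $u(x,t)\mapsto u(\lambda x,\lambda^2t)$ act on solutions, and a solution fixed by all of them is called \emph{forward self-similar}. It has the form $u(x,t)=U(x/\sqrt t)$, and its initial value is homogeneous of degree zero:
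\begin{equation}\label{data}
u_0(x)=\sigma(x/|x|),\qquad \sigma:\Sp^{n-1}\to N .
\end{equation}
The profile $U$ has to solve the elliptic system
\begin{equation}\label{profile}
\tau(U)=\tfrac12(\beta J-\alpha)(y\cdot\nabla U)\quad\text{in }\R^n
\end{equation}
and to approach $u_0$ at infinity. We ask whether such a profile exists for every $\sigma$ with
\[
E(\sigma):=\int_{\Sp^{n-1}}|\nabla_\omega\sigma|^2\dd\omega<\infty .
\]

Nonconstant data \eqref{data} lie just outside the critical space $\dot H^{n/2}$, in which small data give global solutions \cite{BIKT1}. For $n=2$ their energy is infinite near the origin, so the theories of finite-energy weak solutions \cite{SSB,NSVZ} and of large equivariant solutions \cite{BIKT2} do not apply to them either. Self-similar Schr\"odinger maps have been constructed by reducing \eqref{profile} to an ordinary differential equation. In one dimension they describe vortex filaments with a corner \cite{GRV}; see \cite{dlH} for the target $\mathbb H^2$. Germain, Shatah and Zeng \cite{GSZ} constructed equivariant profiles in dimension two. Ding, Tang and Zeng \cite{DTZ} found equivariant profiles from $\mathbb C^k$ to $\mathbb{CP}^k$, and Fennell \cite{Fen} extended this to \eqref{LLG}. Without symmetry, Guti\'errez and de Laire \cite{GdL} obtained self-similar solutions of \eqref{LLG} into $\Sp^2$ when $\alpha>0$ and $u_0$ is small in BMO. To our knowledge, existence for large data without symmetry has been open in every dimension $n\geq2$ whenever $\beta\neq0$.

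The corresponding question has been answered for several dissipative equations. Jia and \v Sver\'ak \cite{JS} solved it for the Navier--Stokes system. For the harmonic map heat flow, which is the case $\beta=0$, we refer to Germain and Rupflin \cite{GR}, Deruelle and Lamm \cite{DL}, Deruelle \cite{Der} and Li \cite{Li}. In that case \eqref{profile} is the Euler--Lagrange equation of $\int|\nabla U|^2e^{|y|^2/4}$, and the parabolic monotonicity formula controls the profile at infinity. Equation \eqref{SM} is reversible in time and offers neither tool.

\subsection{Smooth solutions for targets of noncompact type and $n\geq2$}

We solve \eqref{profile} on a ball $B_R$ with boundary value $u_0$ and let $R\to\infty$, as was done for other flows in \cite{Ilm,KT}. The task is to find estimates independent of $R$. Since $J(y\cdot\nabla U)$ is orthogonal to $y\cdot\nabla U$, a solution with $\alpha=0$ obeys the same Pohozaev identity about the origin as a harmonic map. For $n\geq3$ this bounds the energy on every ball $B_r$ by $r^{n-2}E(\sigma)/(n-2)$.

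For $n=2$ the identity gives no bound. In the variables $y=e^s(\cos\theta,\sin\theta)$ it says only that
\[
a(s):=\int_{\Sp^1}|\partial_\theta U|^2\dd\theta=\int_{\Sp^1}|\partial_sU|^2\dd\theta .
\]
We therefore look for an identity with one more derivative. Commuting covariant derivatives then produces a quartic curvature term without a sign. The main observation is that, when the curvature tensor is parallel, this term is an exact derivative in $s$. This leads to a quantity $\Lambda(s)$, defined in \eqref{Lambda}, for which
\begin{equation}\label{two}
\Lambda'\geq h^2a,\qquad \Big(\frac{\Lambda}{h^2}\Big)'\geq-\frac{5a^3+17a}{h^2},\qquad h=\frac{e^{2s}}2 .
\end{equation}
Wherever $\Lambda/h^2$ decreases, the first inequality gives $a\leq4\Lambda/h^2$. The second then becomes a closed differential inequality, which carries the bound on $\partial B_R$ inward.

\begin{theorem}\label{thm1}
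Let $N$ be a Hermitian symmetric space of noncompact type, with distance $d$. Let $n\geq2$ and $\sigma\in H^1(\Sp^{n-1};N)$, and put $A=1+E(\sigma)$. There is $U\in C^\infty(\R^n;N)$ such that $u(x,t)=U(x/\sqrt t)$ solves \eqref{SM} and
\begin{equation}\label{init}
\lim_{t\to0+}\int_{B_r}d(u(x,t),u_0(x))^2\dd x=0\qquad\text{for every }r>0 .
\end{equation}
For all $r,t>0$,
\begin{equation}\label{energy}
\int_{B_r}|\nabla u(x,t)|^2\dd x\leq
\begin{cases}
CA^3\log(2+r/\sqrt t),&n=2,\\[1mm]
\dfrac{r^{n-2}}{n-2}\,E(\sigma),&n\geq3,
\end{cases}
\end{equation}
and for $r\geq\sqrt t$,
\begin{equation}\label{rate}
\int_{r<|x|<2r}\min\big\{d(u,u_0),d(u,u_0)^2\big\}\dd x\leq CA^3\,t\,r^{n-2}.
\end{equation}
The constant $C$ depends only on $n$ and $N$.
\end{theorem}

\begin{remark}
The admissible targets include $\mathbb H^2$, the complex hyperbolic spaces and the Siegel upper half-spaces. For $n=2$ the datum is any closed curve of finite energy in $N$.
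\end{remark}

\begin{remark}
Apply the theorem to $(N,-J)$ and reverse time. Then every such $u_0$ is also the value at $t=0$ of a Schr\"odinger map that is smooth for $t<0$. Unless $\sigma$ is constant, these maps have infinite total energy.
\end{remark}

\subsection{Existence and partial regularity for compact targets and $n\geq3$}

For a compact target we replace the constraint $U\in N$ by a Ginzburg--Landau penalty, as in \cite{CS,DL}, and extend $J$ to a field of skew-symmetric matrices. The Pohozaev bound survives this change. On bounded sets the right-hand side of \eqref{profile} is of lower order, so the small-energy regularity theory for harmonic maps can be used even though the flow may be purely dispersive.

\begin{theorem}\label{thm2}
Let $N\subset\R^L$ be an isometrically embedded compact K\"ahler manifold. Let $n\geq3$, $\sigma\in H^1(\Sp^{n-1};N)$, $\alpha\geq0$ and $\alpha^2+\beta^2=1$. Then \eqref{profile} has a weak solution $U\in H^1_{\loc}(\R^n;N)$ that is smooth outside a closed set of locally finite $\mathcal H^{n-2}$ measure. The corresponding weak solution $u(x,t)=U(x/\sqrt t)$ of \eqref{LLG} satisfies, for all $r,t>0$,
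\begin{equation}\label{est2}
\int_{B_r}|\nabla u|^2\dd x\leq\int_{B_r}|\nabla u_0|^2\dd x,\qquad
\int_{B_r}|u-u_0|^2\dd x\leq C(1+E(\sigma))\,t\,r^{n-2},
\end{equation}
with $C=C(n,N)$. In particular $u(t)\to u_0$ strongly in $H^1_{\loc}$ as $t\to0$.
\end{theorem}

\begin{remark}
Singularities cannot be avoided in general. If $n=3$, $N=\Sp^2$ and $\sigma$ has nonzero degree, the strong convergence forces $U$ to have nonzero degree on some large sphere. We do not treat compact targets for $n=2$, where the first inequality in \eqref{two} uses the sign of the curvature. We make no claim of uniqueness.
\end{remark}

\medskip
\noindent\textbf{Notations.} $B_r(y_0)$ is the open ball in $\R^n$, and $B_r=B_r(0)$. We write $y=e^s\omega$ with $\omega\in\Sp^{n-1}$, and
\[
h=\tfrac12e^{2s},\qquad U_s=y\cdot\nabla U,\qquad |DU|^2=|U_s|^2+|\nabla_\omega U|^2=|y|^2|\nabla U|^2 .
\]
A prime means $\mathrm d/\mathrm ds$, so that $h'=2h$. On $B_R$ we put $S=\log R$. The curvature tensor is $\Rm(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, and $K(X,Y)=\ip{\Rm(X,Y)Y}{X}$.

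\section{Preliminary}

\subsection{Hermitian symmetric spaces of noncompact type}\label{S21}

Such a space is simply connected, has nonpositive sectional curvature and satisfies $\nabla\Rm=0$; see \cite[Chapters V and VIII]{Hel}. Multiplying the metric by a constant does not change \eqref{SM}, so we assume that the sectional curvatures lie in $[-1,0]$.

Fix $o\in N$ and identify $N$ with $\R^m$ through $\exp_o$. We define $H^1(\Sp^{n-1};N)$ as the set of $\sigma\in H^1(\Sp^{n-1};\R^m)$ whose energy $E(\sigma)$, computed in the metric of $N$, is finite. Radial retraction onto a ball about $o$ is $1$-Lipschitz in $N$. By retracting and then mollifying, we find smooth maps $\sigma_k$ with
\begin{equation}\label{approx}
d(\sigma_k,\sigma)\to0\ \text{ in }L^2(\Sp^{n-1}),\qquad\limsup_{k\to\infty}E(\sigma_k)\leq E(\sigma).
\end{equation}

The Busemann function of a unit speed ray $\gamma$ is $b(p)=\lim_{t\to\infty}(d(p,\gamma(t))-t)$. It is $C^2$ and has unit gradient. Moreover $-\nabla_Z\nabla b$ is the initial derivative of the bounded Jacobi field with initial value $Z$ along the ray with initial velocity $-\nabla b$; see \cite{HI}. Using the ray from $p$ through $p'$, we see that
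\begin{equation}\label{supb}
d(p,p')=\sup_b\big(b(p)-b(p')\big).
\end{equation}

\begin{lemma}\label{lem-bus}
There is $\kappa=\kappa(N)$ such that every Busemann function satisfies
\[
\kappa^{-1}\ip{JZ}{\nabla b}^2\leq\nabla^2b(Z,Z)\leq|Z|^2\qquad\text{for all }Z\in TN .
\]
\end{lemma}

\begin{proof}
Put $v=\nabla b$. The symmetric operator $\mathcal L=-\Rm(\cdot,v)v$ has spectrum in $[0,1]$ and is parallel along the ray. In a parallel frame the bounded Jacobi field is $\exp(-t\mathcal L^{1/2})Z$. Hence $\nabla^2b=\mathcal L^{1/2}$, and
\[
-K(Z,v)\leq\nabla^2b(Z,Z)\leq|Z|^2 .
\]
Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition at the point under consideration. There is an invariant form $\mathcal B$ on $\mathfrak g$, a positive multiple of the Killing form on each simple factor, which equals the metric on $\mathfrak p$ and is negative definite on $\mathfrak k$. We have $\Rm(X,Y)Z=-[[X,Y],Z]$, and $J=\operatorname{ad}Z_0$ on $\mathfrak p$ for some $Z_0\in\mathfrak k$ \cite[Chapters IV and VIII]{Hel}. Thus
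\[
K(Z,v)=\mathcal B([Z,v],[Z,v]),\qquad\ip{JZ}{v}=\mathcal B(Z_0,[Z,v]).
\]
The Cauchy--Schwarz inequality on $\mathfrak k$ gives $\ip{JZ}v^2\leq-\kappa K(Z,v)$ with $\kappa=-\mathcal B(Z_0,Z_0)$. By homogeneity $\kappa$ does not depend on the point.
\end{proof}

We shall measure the distance from a profile to its datum by
\begin{equation}\label{G}
G(p,p')=\sqrt{1+d(p,p')^2}-1 .
\end{equation}
This function is smooth on $N\times N$, has bounded gradient and is comparable to $\min\{d,d^2\}$. Its Hessian is bounded as well. Indeed, the Hessian is nonnegative because $d$ is convex on $N\times N$, and by Hessian comparison its two diagonal blocks are at most $d\coth d/\sqrt{1+d^2}\leq\sqrt2$.

\subsection{Compact targets and the penalized system}\label{S22}

Let $N\subset\R^L$ be compact. We write $\Pi_p$ for the orthogonal projection onto $T_pN$ and $\mathrm{II}$ for the second fundamental form. In this case we put $G(p,p')=|p-p'|^2$.

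\begin{definition}
A map $U\in H^1_{\loc}(\Omega;N)$ is a weak solution of \eqref{profile} in $\Omega\subset\R^n$ if
\begin{equation}\label{weak}
\Delta U=\mathrm{II}_U(\nabla U,\nabla U)+\tfrac12(\beta J-\alpha)(y\cdot\nabla U)\quad\text{in }\mathcal D'(\Omega).
\end{equation}
\end{definition}

Choose $\delta>0$ so that the nearest point projection $\pi_N$ is smooth on $\{\dist(\cdot,N)<3\delta\}$. Let $\chi$ be smooth and nondecreasing, with $\chi(z)=z$ for $z\leq\delta^2$ and $\chi$ constant for $z\geq4\delta^2$. Put $F(p)=\frac12\chi(\dist(p,N)^2)$. Where $\dist(p,N)\leq\delta$, we have $\nabla F=p-\pi_N(p)$ and $\nabla^2F=I-\Pi_{\pi_N(p)}+O(|\nabla F|)$. Elsewhere $F\geq\delta^2/2$. Therefore
\begin{equation}\label{HessF}
\nabla^2F\geq-C(|\nabla F|+F)\,I\quad\text{in }\R^L .
\end{equation}
Let $\widetilde J$ be a smooth, compactly supported field of skew-symmetric matrices on $\R^L$ with $\widetilde J(p)=J_p\Pi_p$ on $N$. The penalized system for $U:B_R\to\R^L$ is
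\begin{equation}\label{GL}
\Delta U=\eps^{-2}\nabla F(U)+f,\qquad f=\tfrac12\big(\beta\widetilde J(U)-\alpha\big)(y\cdot\nabla U).
\end{equation}

\subsection{Useful lemmas}

We first record the Pohozaev identity.

\begin{lemma}\label{lem-poh}
Let $U$ be smooth on $\overline B_R$. Suppose either that $U$ solves \eqref{profile} and $W=0$, or that $U$ solves \eqref{GL} and $W=\eps^{-2}F(U)$. Put
\[
\Theta(s)=\int_{\Sp^{n-1}}\big(|\nabla_\omega U|^2-|U_s|^2+2e^{2s}W\big)\dd\omega .
\]
\begin{itemize}
\item[(i)] If $n=2$, $\alpha=0$ and $W=0$, then $\Theta\equiv0$.
\item[(ii)] If $n\geq3$ and $0<r\leq R$, then
\[
\int_{B_r}\big(|\nabla U|^2+2W\big)\dd y\leq\frac{r^{n-2}}{n-2}\int_{\Sp^{n-1}}\big(|\nabla_\omega U|^2+2R^2W\big)\Big|_{s=S}\dd\omega .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We have $|y|^2\Delta=\partial_s^2+(n-2)\partial_s+\Delta_\omega$, and the same formula with covariant derivatives holds for $\tau$. Pair the equation with $|y|^2U_s$ and integrate over $\Sp^{n-1}$. The term containing $\beta$ vanishes by skew-symmetry, and we get
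\[
\Theta'=\int_{\Sp^{n-1}}\big(2(n-2+\alpha h)|U_s|^2+4e^{2s}W\big)\dd\omega\geq0 .
\]
Since $\Theta(-\infty)=0$, this proves (i). For $n\geq3$ the left-hand side in (ii) equals
\begin{align*}
\int_{-\infty}^{\log r}e^{(n-2)s}\Big(\Theta+2\int_{\Sp^{n-1}}|U_s|^2\dd\omega\Big)\dd s
&\leq\int_{-\infty}^{\log r}e^{(n-2)s}\Big(\Theta+\frac{\Theta'}{n-2}\Big)\dd s\\
&=\frac{r^{n-2}}{n-2}\,\Theta(\log r).
\end{align*}
It remains to use $\Theta(\log r)\leq\Theta(S)$.
\end{proof}

The next lemma shows that an energy bound on annuli prevents the boundary value from being lost as $R\to\infty$.

\begin{lemma}\label{lem-trace}
Let $S=\log R\geq1$ and $M\geq1$. Let $U$ be either a smooth solution of \eqref{profile} on $\overline B_R$ with $N$ as in Section~\ref{S21}, or a weak solution in $H^1(B_R;N)$ with $N$ compact. Suppose that $U(R\omega)=\sigma(\omega)$, that $E(\sigma)\leq M$, and that
\begin{equation}\label{annuli}
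\int_{s_0}^{s_0+1}\!\!\int_{\Sp^{n-1}}|DU|^2\dd\omega\dd s\leq M\qquad\text{for }0\leq s_0\leq S-1 .
\end{equation}
Then, with $C=C(n,N)$,
\begin{equation}\label{decay}
\int_{s_0}^{s_0+1}\!\!\int_{\Sp^{n-1}}G(U,\sigma)\dd\omega\dd s\leq CMe^{-2s_0}\qquad\text{for }0\leq s_0\leq S-1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta(s)$ be $0$ for $s\leq s_0$, be $s-s_0$ on $[s_0,s_0+1]$, and be $1$ afterwards. Write $\nabla_1G$ for the gradient on $N$ in the first variable, and put
\[
\xi=(\alpha-\beta J)\nabla_1G(U,\sigma),\qquad\zeta=e^{-ns}\eta(s)\xi .
\]
The field $\xi$ is tangent to $N$ along $U$, and the bounds on $G$ give $|\xi|\leq C$ and $|D\xi|\leq C(|DU|+|\nabla_\omega\sigma|)$. As $\nabla_1G$ vanishes on the diagonal, $\xi$ has zero trace on $\partial B_R$. So $\zeta$ is of class $H^1_0\cap L^\infty$ and is an admissible test field.

Put $g(s)=\int_{\Sp^{n-1}}G(U,\sigma)\dd\omega$, so that $g(S)=0$. Since $\alpha-\beta J$ is an isometry,
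\[
\int_{B_R}\ip{\nabla U}{\nabla\zeta}\dd y=\frac12\int_{B_R}\ip{(\alpha-\beta J)U_s}{\zeta}\dd y=\frac12\int_{s_0}^S\eta g'\dd s=-\frac12\int_{s_0}^{s_0+1}g\dd s .
\]
The first integral is bounded in absolute value by
\[
C\int_{s_0}^Se^{-2s}\int_{\Sp^{n-1}}|DU|\big(1+|DU|+|\nabla_\omega\sigma|\big)\dd\omega\dd s .
\]
Covering $[s_0,S]$ by unit intervals and using \eqref{annuli}, we obtain \eqref{decay}.
\end{proof}

\section{Dirichlet problem on a ball}

Throughout this section $N$ is as in Section~\ref{S21}, $\sigma$ is smooth, and we study
\begin{equation}\label{Dir}
\tau(U)=\tfrac12J(y\cdot\nabla U)\ \text{ in }B_R,\qquad U(R\omega)=\sigma(\omega).
\end{equation}

\subsection{Existence}

\begin{proposition}\label{prop-dir}
For all $n\geq2$ and $R>0$, problem \eqref{Dir} has a solution $U\in C^\infty(\overline B_R;N)$. It satisfies
\begin{equation}\label{Boch}
\Delta|\nabla U|^2\geq-\tfrac18|y|^2|\nabla U|^2 .
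\end{equation}
\end{proposition}

\begin{proof}
Let $V:\overline B_R\to\R^m\cong N$ be a smooth extension of the boundary value. For $\mu\in[0,1]$ consider
\begin{equation}\label{Dirmu}
\tau(U)=\tfrac\mu2J(y\cdot\nabla U)\ \text{ in }B_R,\qquad U=\mu V\ \text{ on }\partial B_R .
\end{equation}
We first estimate smooth solutions. Constants in this proof may depend on $R$ and $V$, but not on $\mu$.

\emph{Step 1: the image and the boundary gradient.} Let $b$ be a Busemann function, and put $w=\ip{J\partial_rU}{\nabla b}$. By Lemma~\ref{lem-bus},
\[
\Delta(b\circ U)=\sum_i\nabla^2b(\partial_iU,\partial_iU)+\frac{\mu|y|}2w\geq\frac{w^2}\kappa-\frac R2|w|\geq-\frac{\kappa R^2}{16}.
\]
The same lemma gives $|\Delta(b\circ(\mu V))|\leq C$ uniformly in $b$. The maximum principle yields $b(U)-b(\mu V)\leq C(R^2-|y|^2)$, and \eqref{supb} then gives
\[
d(U,\mu V)\leq C(R^2-|y|^2).
\]
Thus $U$ takes values in a fixed compact set, and $|\nabla U|\leq C$ on $\partial B_R$.

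\emph{Step 2: the interior gradient.} We have $\nabla_i\tau(U)=\frac\mu2J(\partial_iU+\sum_jy_j\nabla_i\partial_jU)$. The curvature is nonpositive, so Bochner's formula gives
\[
\tfrac12\Delta|\nabla U|^2\geq|\nabla^2U|^2+\sum_i\ip{\nabla_i\tau(U)}{\partial_iU}\geq|\nabla^2U|^2-\frac{|y|}2|\nabla^2U||\nabla U|\geq-\frac{|y|^2}{16}|\nabla U|^2 .
\]
This is \eqref{Boch}. The function $\phi=d(U,o)^2$ satisfies $\Delta\phi\geq2|\nabla U|^2-C|\nabla U|\geq|\nabla U|^2-C$. Hence $\Delta(|\nabla U|^2+R^2\phi/8)\geq-C$. By Step 1 and the maximum principle, $|\nabla U|\leq C$ in $B_R$.

\emph{Step 3: the degree.} Let $\Gamma$ denote the Christoffel symbols of $N$. For $z\in\mathcal X=C^1(\overline B_R;\R^m)$, let $\mathcal T_\mu z$ be the solution $v$ of
\[
\Delta v=-\Gamma(z)(\nabla z,\nabla z)+\tfrac\mu2J(z)(y\cdot\nabla z),\qquad v|_{\partial B_R}=\mu V .
\]
By the $W^{2,p}$ estimates, $(\mu,z)\mapsto\mathcal T_\mu z$ is continuous and compact. Its fixed points are smooth solutions of \eqref{Dirmu} by elliptic regularity, so they lie in a fixed ball of $\mathcal X$. For $\mu=0$ the function $\phi$ is subharmonic and vanishes on $\partial B_R$, and the only fixed point is $0$. Its index is $1$, because $\|\mathcal T_0z\|_{\mathcal X}=O(\|z\|_{\mathcal X}^2)$ near $0$. Homotopy invariance of the Leray--Schauder degree gives a fixed point of $\mathcal T_1$.
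\end{proof}

\subsection{A monotonicity formula for $n=2$}

Let $n=2$ and let $U$ be a smooth solution of \eqref{Dir}. Until the end of this section, $\int$ without limits means $\int_{\Sp^1}\mathrm d\theta$ at fixed $s$, and $\|\cdot\|$ is the norm of $L^2(\Sp^1)$. Put
\[
X=\partial_sU,\qquad Y=\partial_\theta U,\qquad P=\nabla_\theta Y,\qquad Q=\nabla_\theta X .
\]
The equation and the commutation rules read
\begin{equation}\label{rules}
\nabla_sX=hJX-P,\qquad\nabla_sY=Q,\qquad\nabla_sP=\nabla_\theta Q+\Rm(X,Y)Y .
\end{equation}
Define the quartic expression
\[
\Phi(X,Y)=K(X,JX)+K(Y,JY)-2K(X,Y)-6K(X,JY),\qquad q(s)=\frac18\int\Phi(X,Y).
\]
Since the sectional curvatures lie in $[-1,0]$,
\begin{equation}\label{qbound}
q\leq\int|X|^2|Y|^2 .
\end{equation}
As the next proof shows, $\Phi$ is the real part of a quartic analogue of the Hopf differential, built from the holomorphic sectional curvature. The same curvature polynomial appears in a conservation law for one-dimensional Schr\"odinger maps \cite{PWW}.

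\begin{lemma}\label{lem-q}
We have $\displaystyle q'=h\int\ip{\Rm(X,Y)Y}{JX}$.
\end{lemma}

\begin{proof}
Let $T$ be the symmetric $4$-linear form with $T(Z,Z,Z,Z)=K(Z,JZ)$. It is parallel, since $\Rm$ and $J$ are. On a K\"ahler manifold $\Rm(Y,JX)=\Rm(X,JY)$, and the Bianchi identity gives
\begin{equation}\label{bisec}
\ip{\Rm(X,JX)JY}{Y}=K(X,Y)+K(X,JY).
\end{equation}
Taking the coefficient of $t^2$ in $K(X+tY,JX+tJY)$, we find
\[
6T(X,X,Y,Y)=2\ip{\Rm(X,JX)JY}Y+4K(X,JY)=2K(X,Y)+6K(X,JY).
\]
Hence $\Phi=T(X,X,X,X)-6T(X,X,Y,Y)+T(Y,Y,Y,Y)$. The partial differentials of $\Phi$ in $X$ and in $Y$ are
\[
\ell_1=4T(X,X,X,\cdot)-12T(X,Y,Y,\cdot),\qquad \ell_2=4T(Y,Y,Y,\cdot)-12T(X,X,Y,\cdot).
\]
Those of $\Psi=4T(X,X,X,Y)-4T(X,Y,Y,Y)$ are $-\ell_2$ and $\ell_1$. By \eqref{rules},
\[
\partial_s\Phi+\partial_\theta\Psi=\ell_1(hJX-P)+\ell_2(Q)-\ell_2(Q)+\ell_1(P)=h\,\ell_1(JX).
\]
Now $\ell_1(JX)$ is the derivative of $\Phi(e^{\vartheta J}X,Y)$ at $\vartheta=0$. By \eqref{bisec},
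\[
\Phi=K(X,JX)+K(Y,JY)-6\ip{\Rm(X,JX)JY}Y+4K(X,Y).
\]
The rotation $X\mapsto e^{\vartheta J}X$ fixes $X\wedge JX$, so it changes only the last term. Thus $\ell_1(JX)=8\ip{\Rm(X,Y)Y}{JX}$, and integration in $\theta$ ends the proof.
\end{proof}

By Lemma~\ref{lem-poh}(i) we may put $a=\|X\|^2=\|Y\|^2$. We also set
\begin{equation}\label{cD}
c=\int\ip P{JX}=\int\ip Q{JY},\qquad\mathcal D=\|P\|^2+\|Q\|^2-\int K(X,Y).
\end{equation}
The two expressions for $c$ agree by integration by parts, and $\mathcal D\geq\|P\|^2$. The monotone quantity is
\begin{equation}\label{Lambda}
\Lambda=\tfrac12h^2a-hc+q+a' .
\end{equation}

\begin{proposition}[Monotonicity formula]\label{prop-mono}
We have $\Lambda(-\infty)=0$, and for $s\leq S$,
\begin{gather}
\Lambda'=h^2a+2\big\|P-\tfrac h2JX\big\|^2+2\big\|Q-\tfrac h2JY\big\|^2-2\int K(X,Y),\label{mono1}\\
\Lambda'-4\Lambda\geq-5a^3-17a .\label{mono2}
\end{gather}
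\end{proposition}

\begin{proof}
Since $U$ is smooth at the origin, $X,Y,P,Q$ are $O(e^s)$ as $s\to-\infty$. Differentiating $a=\|X\|^2$ with \eqref{rules}, we get
\begin{equation}\label{aprime}
a'=-2\int\ip XP ,
\end{equation}
so $\Lambda(-\infty)=0$. One more differentiation gives
\[
a''=-2\int\ip{hJX-P}P-2\int\ip X{\nabla_\theta Q+\Rm(X,Y)Y}=2\mathcal D-2hc .
\]
Next, $\int\ip{\nabla_\theta Q}{JX}=-\int\ip Q{JQ}=0$ and $\ip P{J\nabla_sX}=-h\ip PX$. Therefore
\[
c'=\int\ip{\Rm(X,Y)Y}{JX}+\frac h2a' .
\]
By Lemma~\ref{lem-q} this says that $\frac12h^2a'-hc'+q'=0$. Since $h'=2h$, it follows that
\begin{equation}\label{Lprime}
\Lambda'=2h^2a-2hc+a''=2h^2a-4hc+2\mathcal D .
\end{equation}
Expanding the squares in \eqref{mono1} and using \eqref{cD}, we obtain the same expression. This proves \eqref{mono1}.

From \eqref{Lambda} and \eqref{Lprime},
\[
\Lambda'-4\Lambda=2\mathcal D-4q-4a' .
\]
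On the circle, $\max|Y|^2\leq\frac a{2\pi}+\int|Y||P|\leq\frac a{2\pi}+\sqrt{a\mathcal D}$. Hence \eqref{qbound} and \eqref{aprime} give
\[
4q\leq a^2+4a^{3/2}\mathcal D^{1/2}\leq a^2+4a^3+\mathcal D,\qquad 4|a'|\leq8\sqrt{a\mathcal D}\leq16a+\mathcal D .
\]
As $a^2\leq a+a^3$, inequality \eqref{mono2} follows.
\end{proof}

\subsection{Uniform energy estimate for $n=2$}

\begin{proposition}\label{prop-2d}
Let $n=2$ and $A=1+E(\sigma)$. There are an absolute constant $C$ and a radius $R_0(\sigma)$ such that, for $R\geq R_0(\sigma)$, every smooth solution of \eqref{Dir} satisfies
\[
\int_{B_1}|\nabla U|^2\dd y\leq CA^3,\qquad\int_{B_{er}\setminus B_r}|\nabla U|^2\dd y\leq CA^3\quad\text{for }1\leq r\leq R/e .
\]
\end{proposition}

\begin{proof}
Since $K\leq0$, formula \eqref{mono1} gives $\Lambda'\geq h^2a$. In particular $\Lambda$ is nonnegative and nondecreasing. Put $\lambda=\Lambda/h^2$.

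\emph{Step 1: the boundary value.} At $s=S$ the fields $Y$ and $P$ depend only on $\sigma$, and $\|X\|^2=a=E(\sigma)$. By \eqref{qbound}, \eqref{cD} and \eqref{aprime},
\[
\Lambda(S)\leq\tfrac12h^2E(\sigma)+(h+2)E(\sigma)^{1/2}\|P\|+E(\sigma)\max|Y|^2,\qquad h=R^2/2 .
\]
We can therefore choose $R_0(\sigma)$ so that $\lambda(S)\leq A$ and $h(S)\geq26A$ whenever $R\geq R_0(\sigma)$.

\emph{Step 2: a closed differential inequality.} Proposition~\ref{prop-mono} gives
\[
\lambda'+4\lambda\geq a,\qquad\lambda'\geq-h^{-2}(5a^3+17a).
\]
At a point where $\lambda'<0$, the first inequality shows that $a\leq4\lambda$, and the second then gives
\begin{equation}\label{ode}
\lambda'\geq-h^{-2}(320\lambda^3+68\lambda).
\end{equation}
Where $\lambda'\geq0$, \eqref{ode} holds because $\lambda\geq0$. So it holds for all $s\leq S$.

Define $s_*\leq S$ by $h(s_*)=26A$. Suppose that $s\in[s_*,S]$ and that $\lambda\leq2A$ on $[s,S]$. Since $A\geq1$ and $\int_s^\infty h^{-2}=\frac14h(s)^{-2}$, inequality \eqref{ode} yields
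\[
\lambda(s)\leq A+\frac{2696A^3}{4h(s)^2}\leq A+\frac{674}{676}A<2A .
\]
By continuity, $\lambda\leq2A$ on all of $[s_*,S]$. For $s\leq s_*$ we use $\Lambda(s)\leq\Lambda(s_*)$. Thus
\begin{equation}\label{Lbound}
\Lambda(s)\leq2A\max\{h(s),26A\}^2\qquad\text{for all }s\leq S .
\end{equation}

\emph{Step 3: annuli.} For $0\leq s_0\leq S-1$ and $r=e^{s_0}$, we get from $\Lambda'\geq h^2a$ and \eqref{Lbound} that
\[
\int_{B_{er}\setminus B_r}|\nabla U|^2\dd y=2\int_{s_0}^{s_0+1}a\dd s\leq\frac{2\Lambda(s_0+1)}{h(s_0)^2}\leq CA^3 .
\]

\emph{Step 4: the unit ball.} Fix $s$, and let $\rho(\theta)$ be the distance from $U(s,\theta)$ to $U(s,0)$. The curve is closed, so $\rho\leq\frac12\sqrt{2\pi a}$. Nonpositive curvature gives $\partial_\theta^2(\rho^2/2)\geq|Y|^2-\rho|P|$. Integrating over the circle, we get $a\leq\pi\sqrt a\,\|P\|$. On the other hand, by \eqref{mono1},
\[
\|P\|^2\leq2\big\|P-\tfrac h2JX\big\|^2+\tfrac12h^2a\leq\Lambda' .
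\]
Hence $a\leq\pi^2\Lambda'$, and $\int_{B_1}|\nabla U|^2=2\int_{-\infty}^0a\dd s\leq2\pi^2\Lambda(0)\leq CA^3$.
\end{proof}

\section{Profile system: existence, regularity and decay}

\subsection{Targets of noncompact type}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Take smooth $\sigma_k$ as in \eqref{approx}, with $E(\sigma_k)\leq A$. Take $R_k\to\infty$, with $R_k\geq R_0(\sigma_k)$ if $n=2$. Let $U_k$ be a solution on $B_{R_k}$ with boundary value $\sigma_k$, given by Proposition~\ref{prop-dir}. By Proposition~\ref{prop-2d} for $n=2$ and Lemma~\ref{lem-poh}(ii) for $n\geq3$, we have for $r\leq R_k$
\begin{equation}\label{Uk}
\int_{B_r}|\nabla U_k|^2\dd y\leq
\begin{cases}
CA^3\log(2+r),&n=2,\\
r^{n-2}E(\sigma_k)/(n-2),&n\geq3 .
\end{cases}
\end{equation}
The same results show that \eqref{annuli} holds with $M=CA^3$. So $U_k$ and $\sigma_k$ satisfy \eqref{decay}.

By \eqref{Boch}, \eqref{Uk} and the local maximum principle for subsolutions \cite[Theorem 9.20]{GT}, $|\nabla U_k|$ is bounded on each compact set, uniformly in $k$. By \eqref{approx} and \eqref{decay} with $s_0=0$, the functions $d(U_k,o)$ are bounded in $L^1(B_e\setminus B_1)$. Hence the maps $U_k$ are locally uniformly bounded. Interior elliptic estimates now give a subsequence converging in $C^\infty_{\loc}$ to a solution $U$ of \eqref{profile} with $(\alpha,\beta)=(0,1)$.

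The bounds \eqref{annuli}, \eqref{decay} and \eqref{Uk} pass to the limit and hold for all $s_0\geq0$ and $r>0$. The substitution $y=x/\sqrt t$ turns \eqref{Uk} into \eqref{energy} and \eqref{decay} into \eqref{rate}.

It remains to prove \eqref{init}. On $(0,1)\times\Sp^{n-1}$ consider
\[
w_{s_0}(s,\omega)=d\big(U(e^{s_0+s}\omega),\sigma(\omega)\big).
\]
By \eqref{annuli} the gradients of these functions are bounded in $L^2$, and by \eqref{decay} they tend to $0$ in $L^1$ as $s_0\to\infty$. By the Poincar\'e inequality and Rellich's theorem they tend to $0$ in $L^2$. Summing over annuli, we find that $\rho^{-n}\int_{B_\rho}d(U,u_0)^2\dd y\to0$ as $\rho\to\infty$. With $\rho=r/\sqrt t$ this is \eqref{init}.
\end{proof}

\subsection{Compact targets}

From now on $n\geq3$, and we use the notation of Section~\ref{S22}. Choose $L_0$ so that $\{|p|<L_0\}$ contains $N$ and the supports of $\nabla F$ and $\widetilde J$.

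\subsubsection{The penalized problem}

\begin{lemma}\label{lem-GL}
Let $R,\eps>0$, and let $\psi\in C^\infty(\partial B_R;\R^L)$ satisfy $|\psi|\leq L_0$. Then \eqref{GL} has a solution $U\in C^\infty(\overline B_R;\R^L)$ with $U=\psi$ on $\partial B_R$ and $|U|\leq L_0$.
\end{lemma}

\begin{proof}
For $z\in C^1(\overline B_R;\R^L)$, let $\mathcal Tz$ solve the Poisson equation with boundary value $\psi$ whose right-hand side is that of \eqref{GL} evaluated at $z$. The map $\mathcal T$ is continuous and compact. Suppose that $U=\mu\mathcal TU$ with $\mu\in[0,1]$. Then $U$ is smooth, and on the open set $\{|U|>L_0\}$ we have
\[
\big(\Delta+\tfrac{\mu\alpha}2y\cdot\nabla\big)|U|^2=2|\nabla U|^2\geq0 .
\]
By the maximum principle this set is empty. For $p>n$ it follows that $\|U\|_{W^{2,p}}\leq C(1+\|\nabla U\|_{L^p})$, with $C$ independent of $\mu$. Interpolation with $|U|\leq L_0$ bounds $U$ in $W^{2,p}$, hence in $C^1$. Schaefer's theorem \cite[Theorem 11.3]{GT} gives a fixed point.
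\end{proof}

\subsubsection{Compactness lemma}

The following argument is that of Schoen \cite{Sch} and of Chen and Struwe \cite{CS}. We give the details needed to accommodate the term $f$.

\begin{lemma}\label{lem-comp}
Let $\eps_k\to0$, and let $U_k$ be smooth solutions of \eqref{GL} in $B_\rho$ with $\eps=\eps_k$ and $|U_k|\leq L_0$. Suppose that $\en_k=\frac12|\nabla U_k|^2+\eps_k^{-2}F(U_k)$ is bounded in $L^1(B_\rho)$. Then a subsequence converges weakly in $H^1(B_\rho)$ to a weak solution $U:B_\rho\to N$ of \eqref{profile}. It is smooth outside a relatively closed set $\Sigma$ with $\mathcal H^{n-2}(\Sigma)<\infty$.
\end{lemma}

\begin{proof}
In Steps 1 and 2 we drop the index $k$, and constants depend only on $n$, $N$ and $\rho$. We have $|f|\leq C|\nabla U|$ and $|\nabla f|\leq C(|\nabla^2U|+|\nabla U|^2+|\nabla U|)$.

\emph{Step 1: two inequalities.} Equation \eqref{GL} gives
\[
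\sum_i\partial_i\big(\en\delta_{ij}-\partial_iU\cdot\partial_jU\big)=-f\cdot\partial_jU .
\]
Multiply by $(y-y_0)_j$, sum over $j$, and integrate over $B_r(y_0)\Subset B_\rho$. For $I(r)=\int_{B_r(y_0)}\en$ we obtain $(n-2)I\leq rI'+CrI$. Thus
\begin{equation}\label{locmono}
e^{Cr}r^{2-n}I(r)\ \text{ is nondecreasing in }r .
\end{equation}
Differentiating \eqref{GL} gives
\[
\Delta\en=|\nabla^2U|^2+\eps^{-4}|\nabla F|^2+2\eps^{-2}\sum_i\nabla^2F(\partial_iU,\partial_iU)+\nabla U\cdot\nabla f+\eps^{-2}\nabla F\cdot f .
\]
By \eqref{HessF} and Young's inequality,
\begin{equation}\label{BochGL}
\Delta\en\geq\tfrac12|\nabla^2U|^2-C\en(1+\en).
\end{equation}

\emph{Step 2: small energy.} We claim that there is $\delta_0>0$ such that, for $r\leq1$ and $B_{2r}(y_0)\Subset B_\rho$,
\begin{equation}\label{small}
\int_{B_{2r}(y_0)}\en\leq\delta_0r^{n-2}\quad\Longrightarrow\quad\en\leq16r^{-2}\ \text{ in }B_{r/2}(y_0).
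\end{equation}
Let $y_1$ maximize $(r-|y-y_0|)^2\en(y)$ over $\overline B_r(y_0)$. Put $\ell=\frac12(r-|y_1-y_0|)$ and $\en_*=\en(y_1)$. If $\ell^2\en_*\leq1$, the conclusion of \eqref{small} holds. Otherwise $r_*=\en_*^{-1/2}<\ell$, and $\en\leq4\en_*$ in $B_{r_*}(y_1)$. As $\en_*>1$, \eqref{BochGL} gives $\Delta\en\geq-Cr_*^{-2}\en$ in this ball. The local maximum principle and \eqref{locmono} then yield
\[
1=r_*^2\en_*\leq Cr_*^{2-n}\int_{B_{r_*}(y_1)}\en\leq Cr^{2-n}\int_{B_r(y_1)}\en\leq C\delta_0,
\]
which is impossible for small $\delta_0$.

\emph{Step 3: the regular set.} Pass to a subsequence such that $U_k\rightharpoonup U$ in $H^1$ and $\en_k\dd y\rightharpoonup\nu$ as Radon measures on $B_\rho$. Since $\int F(U_k)\to0$, the limit takes values in $N$. Let $\Omega$ be the open set of points near which $\en_k$ is uniformly bounded, and put $\Sigma=B_\rho\setminus\Omega$. By \eqref{small}, every $y_0\in\Sigma$ satisfies $\nu(\overline B_{2r}(y_0))\geq\delta_0r^{n-2}$ for all small $r$. Vitali's covering lemma gives $\mathcal H^{n-2}(\Sigma)\leq C\nu(B_\rho)<\infty$.

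Integrating \eqref{BochGL} against a cutoff shows that $U_k$ is bounded in $H^2_{\loc}(\Omega)$. It is also bounded in $W^{1,\infty}_{\loc}(\Omega)$, so it converges locally uniformly and strongly in $H^1_{\loc}(\Omega)$. On compact subsets of $\Omega$ and for large $k$, the vector $\Delta U_k-f_k$ is normal to $N$ at $\pi_N(U_k)$. In the limit,
\[
\Pi_U\Delta U=\tfrac12(\beta J-\alpha)(y\cdot\nabla U).
\]
The normal part of $\Delta U$ is $\mathrm{II}_U(\nabla U,\nabla U)$, so \eqref{weak} holds in $\Omega$. Its right-hand side is locally bounded there, and elliptic regularity shows that $U\in C^\infty(\Omega)$.

\emph{Step 4: removal of $\Sigma$.} Let $\varphi\in C_c^\infty(B_\rho;\R^L)$. The compact set $\Sigma\cap\operatorname{supp}\varphi$ has finite $\mathcal H^{n-2}$ measure, hence zero $2$-capacity \cite[Section 4.7]{EG}. So there are Lipschitz functions $0\leq\psi_j\leq1$, equal to $1$ near this set, with $\psi_j\to0$ in $H^1(B_\rho)$ and almost everywhere. Test \eqref{weak} with $(1-\psi_j)\varphi$. Its right-hand side is integrable, so we may let $j\to\infty$. Thus \eqref{weak} holds in $B_\rho$.
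\end{proof}

\subsubsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Applying the heat semigroup of $\Sp^{n-1}$ to $\sigma$ for a short time, we get smooth maps $\sigma_\eps:\Sp^{n-1}\to\R^L$ with
\[
|\sigma_\eps|\leq L_0,\qquad E(\sigma_\eps)\leq E(\sigma),\qquad\|\sigma_\eps-\sigma\|_{L^2}\leq\eps^2 .
\]
Let $U_{R,\eps}$ be a solution from Lemma~\ref{lem-GL} with $U_{R,\eps}(R\omega)=\sigma_\eps(\omega)$. Since $F(\sigma_\eps)\leq C|\sigma_\eps-\sigma|^2$, Lemma~\ref{lem-poh}(ii) gives
\begin{equation}\label{GLen}
\int_{B_r}\big(|\nabla U_{R,\eps}|^2+2\eps^{-2}F(U_{R,\eps})\big)\dd y\leq\frac{r^{n-2}}{n-2}\big(E(\sigma)+CR^2\eps^2\big),\qquad r\leq R .
\end{equation}

Fix $R\geq e$. By Lemma~\ref{lem-comp}, $U_{R,\eps}$ converges weakly in $H^1(B_R)$, along a sequence $\eps\to0$, to a weak solution $U_R$. Its trace is $\sigma$. By \eqref{GLen} it satisfies \eqref{annuli} with $M=C(1+E(\sigma))$, and hence it satisfies \eqref{decay}.

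Choose $\eps(R)\leq R^{-2}$ with $\|U_{R,\eps(R)}-U_R\|_{L^2(B_R)}\leq1/R$. By \eqref{GLen}, Lemma~\ref{lem-comp} and a diagonal argument, $U_{R,\eps(R)}$ converges weakly in $H^1_{\loc}(\R^n)$, along a sequence $R\to\infty$, to a weak solution $U$ with the stated partial regularity. Moreover,
\[
\int_{B_\rho}|\nabla U|^2\dd y\leq\frac{\rho^{n-2}}{n-2}E(\sigma)=\int_{B_\rho}|\nabla u_0|^2\dd y\qquad\text{for all }\rho>0 .
\]
Along the same sequence $U_R\to U$ in $L^2_{\loc}$, so $U$ satisfies \eqref{decay} for all $s_0\geq0$. Therefore
\[
\int_{B_{er}\setminus B_r}|U-u_0|^2\dd y\leq C(1+E(\sigma))\,r^{n-2}
\]
for $r\geq1$. For $r<1$ this also holds, because $N$ is bounded. Since $n\geq3$, summation over annuli gives $\int_{B_\rho}|U-u_0|^2\dd y\leq C(1+E(\sigma))\rho^{n-2}$.

The substitution $y=x/\sqrt t$ now yields \eqref{est2}. The two bounds in \eqref{est2} show that $u(t)\rightharpoonup u_0$ in $H^1(B_r)$ as $t\to0$, and the first of them makes the convergence strong.
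\end{proof}

\end{document}
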